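\documentclass[12pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\cj}{\mathsf{C}}
\DeclareMathOperator{\e}{\mathrm{e}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\wid}{w}
\newcommand{\norm}[1]{\left\| #1 \right\|}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title[M\"obius orthogonality along polynomials in short intervals]{M\"obius orthogonality of digital sequences along polynomials in all short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $g$ be a non-periodic strongly $b$-multiplicative function of modulus $1$, and let $P$ be a non-constant integer polynomial with positive leading coefficient. We show that $g(P(n))$ is orthogonal to the M\"obius and von Mangoldt functions, with a power saving, in every interval $(x,x+H]$ with $x^{5/9+\varepsilon}\le H\le x$. There is no restriction on the base or on the degree.
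\end{abstract}

\maketitle

\section{Introduction}

Sarnak's conjecture~\cite{Sa} predicts that the M\"obius function $\mu$ is orthogonal to every bounded sequence of entropy zero. Drmota, Mauduit, Rivat and Spiegelhofer~\cite{DMRS} gave explicit sequences of maximal entropy with the same property. They showed that
\begin{equation}\label{eqDMRS}
\sum_{n<N}\mu(n)g(n^2)=o(N)
\end{equation}
for every strongly $b$-multiplicative function $g$ of modulus $1$. The basic example is the Thue--Morse sequence $\mathbf t(n)=(-1)^{s_2(n)}$, which is normal along the squares~\cite{DMR2019}.

The analogue of~\eqref{eqDMRS} for the von Mangoldt function $\Lambda$ was left open in~\cite{DMRS}. Drmota and Rivat~\cite{DR} proved it, with a power saving, when $b$ is prime and the Fourier transform of $g$ has sufficiently small $L^1$-norm. Their condition requires a large base and excludes $\mathbf t$. For polynomials of higher degree, sums without an arithmetic weight were estimated in large prime bases by Drmota, Mauduit and Rivat~\cite{DMR2011}, and for $\mathbf t(n^3)$ by Spiegelhofer~\cite{Sp2023}. For linear polynomials the prime number theorem goes back to Mauduit and Rivat~\cite{MR2010}; see also Menon~\cite{Me}.

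These results concern long intervals. Here we study \emph{every short interval} $(x,x+H]$. The Daboussi--K\'atai criterion, on which~\eqref{eqDMRS} rests, is then unavailable. It compares the values of a sequence at $pn$ and $qn$ for fixed primes $p\ne q$, and these two numbers cannot both lie in the interval when $H=o(x)$.

For comparison, $\mu$ is known to be orthogonal to polynomial phases and nilsequences for $H\ge x^{3/5+\varepsilon}$, by work of Matom\"aki, Shao, Tao and Ter\"av\"ainen~\cite{MSTT}. Matom\"aki, Pandey, Pliego, Ter\"av\"ainen and Wang~\cite{MPPTW} reached the same exponent for $\Lambda$, and Pliego and Wang~\cite{PW} went further for $\mu$ and linear phases. Without a twist, the exponent for $\mu$ was lowered from $11/20$ in~\cite{MT} to $19/35$ in~\cite{MPPTW}, and Guth and Maynard~\cite{GM} obtained $17/30$ for $\Lambda$. Our exponent is $5/9<17/30<3/5$.

\subsection{Notation}
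We write $\T=\R/\Z$, $\e(y)=\exp(2\pi iy)$ and $[N]=\{1,\dots,\lfloor N\rfloor\}$. The distance from $y$ to $\Z$ is $\norm y$, and $\{y\}$ is the fractional part. Averages are denoted by $\E$, complex conjugation by $\cj$, and the sum of digits in base $b$ by $s_b$. The \emph{divisor bound} is the fact that $n$ has $n^{o(1)}$ divisors. Implied constants may depend on all fixed parameters, and the same holds for the positive number $\eta$, which may change from line to line.

\subsection{Main Result}

We begin with the sequence that motivated~\cite{DMRS}.

\begin{theorem}\label{Th1}
For every $\varepsilon>0$ there is $\eta>0$ such that, for $x^{5/9+\varepsilon}\le H\le x$,
\[
\sum_{x<n\le x+H}\mu(n)\mathbf t(n^2)\ll Hx^{-\eta}
\qquad\text{and}\qquad
\sum_{x<n\le x+H}\Lambda(n)\mathbf t(n^2)\ll Hx^{-\eta}.
\]
\end{theorem}

This is a special case of the following statement.

\begin{theorem}\label{Th2}
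Let $b\ge2$, and let $g$ be a non-periodic strongly $b$-multiplicative function of modulus $1$. Let $P\in\Z[X]$ have degree $d\ge1$ and leading coefficient $a_d>0$, and let $d'\ge0$ and $\varepsilon>0$. There is $\eta>0$ such that
\[
\Bigl|\sum_{x<n\le x+H}\mu(n)g(P(n))\e(\phi(n))\Bigr|
+\Bigl|\sum_{x<n\le x+H}\Lambda(n)g(P(n))\e(\phi(n))\Bigr|\ll Hx^{-\eta},
\]
uniformly for large $x$, for $x^{5/9+\varepsilon}\le H\le x$, and for $\phi\in\R[X]$ of degree at most $d'$.
\end{theorem}

\begin{corollary}\label{Cor}
Let $b,P,x,H$ be as above, and let $m\ge2$ be coprime to $b-1$. For every integer $a$, the number of primes $p\in(x,x+H]$ with $s_b(P(p))\equiv a\bmod m$ is
\[
\frac{\pi(x+H)-\pi(x)}m+O(Hx^{-\eta}).
\]
\end{corollary}

By~\cite{GM}, the main term is asymptotic to $H/(m\log x)$ for $H\ge x^{17/30+\varepsilon}$.

One expects Theorem~\ref{Th2} to hold for $H\ge x^{\varepsilon}$. We do not prove this, nor do we reach $x^{1/2+\varepsilon}$. Below $5/9$ our method fails, for example, for products of four factors of sizes $x^{5/18},x^{5/18},x^{5/18},x^{1/6}$. The value of $\eta$ given by the proof is very small.

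\subsection{Strongly $b$-Multiplicative Functions}

A function $g$ on the non-negative integers is \emph{strongly $b$-multiplicative} if $g(kb+a)=g(k)g(a)$ for $k\ge0$ and $0\le a<b$. We always assume $|g|=1$. By~\cite[Proposition~1]{DMRS}, the periodic ones are exactly the functions $\e(jn/(b-1))$. For these the problem is one about arithmetic progressions to a fixed modulus, and from now on $g$ is non-periodic.

A block of $\rho$ consecutive digits is described by the function
\[
\gamma_\rho(y)=g\bigl(\lfloor b^\rho\{y\}\rfloor\bigr)\qquad(y\in\T).
\]

\begin{proposition}\label{PrGowers}
For every $m\ge2$ there is $c>0$ such that $\norm{\gamma_\rho}_{U^m(\T)}\ll b^{-c\rho}$, where $U^m$ denotes the Gowers norm.
\end{proposition}

\begin{proof}
Fan and Konieczny~\cite[Theorem~B and Proposition~6.1]{FK} proved that the $U^m$-norm of $g$ on the interval $[0,N)$ is $O(N^{-c})$. Take $N=b^\rho$. The same bound holds for the norm on $\Z/N\Z$, since the lift to $\Z/2^mN\Z$ is a sum of $2^m$ translates of $g\mathbf 1_{[0,N)}$. Now write each variable in $\T$ as $(n+t)/N$ with $n\in\Z/N\Z$ and $0\le t<1$. When the numbers $t$ are fixed, we obtain a Gowers inner product of translates of $g$ on $\Z/N\Z$, and we apply the Gowers--Cauchy--Schwarz inequality.
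\end{proof}

We will also use the \emph{box inequality}. On a product of $m$ probability spaces, if $|G_i|\le1$ and $G_i$ does not depend on $y_i$, then
\begin{equation}\label{eqbox}
\Bigl|\E_y\, G(y)\prod_{i\le m}G_i(y)\Bigr|^{2^m}\le\E_{y^0,y^1}\prod_{\omega\in\{0,1\}^m}\cj^{|\omega|}G(y^\omega),
\qquad y^\omega=(y_i^{\omega_i})_{i\le m}.
\end{equation}

\subsection{Plan of the Proofs}

In Section~\ref{secCorr} we bound correlations of $g$ along polynomials whose coefficients may be any fixed power of the length of the sum. We remove digits by differencing, as Mauduit and Rivat~\cite{MR2009,MR2010} did, and we end with a Gowers norm, as in Spiegelhofer's work~\cite{Sp2020,Sp2023}. To handle arbitrary degree we use a set with many differences and few sums, due to Haight~\cite{Ha} and Ruzsa~\cite{Ru}. It allows us to remove all unwanted digits while prescribing only a small proportion of the digits of the Taylor coefficients. These prescriptions are controlled by Lemma~\ref{LeStructure}, which adapts an argument of Maynard~\cite{Ma}.

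In Section~\ref{secMulti} we cover the lattice points near the hypersurfaces $y_1\cdots y_k=\text{const}$ by short line segments. A decomposition of this kind for the hyperbola appears in~\cite{MSTT}. Unknown coefficients are then removed by following closed walks in a graph whose edges are the segments. This is a form of the trace method; compare the use of cycles in~\cite{MRT}. Section~\ref{secProof} deduces Theorem~\ref{Th2} by means of Heath-Brown's identity.

\section{Correlation bounds}\label{secCorr}

In this section $R$ is a large integer. The main result is Proposition~\ref{PrCorr}. We first recall Weyl's inequality in several variables, which is the case of the circle in~\cite[Theorem~8.6 and the erratum]{GT}.

\begin{lemma}\label{LeWeyl}
For $m,D\ge1$ there is $C\ge1$ with the following property. Let $p(\mathbf n)=\sum a_{\mathbf e}\mathbf n^{\mathbf e}$ be a real polynomial of degree at most $D$ in $m$ variables, let $0<\delta<1/2$, and let $N_1,\dots,N_m\ge\delta^{-C}$. If the average of $\e(p)$ over $\prod[N_i]$ has modulus at least $\delta$, then there is an integer $1\le k\le\delta^{-C}$ with $\norm{ka_{\mathbf e}}\le\delta^{-C}\mathbf N^{-\mathbf e}$ for all $\mathbf e\ne0$.
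\end{lemma}

In the next statement $D\mathcal A$ denotes the $D$-fold sumset.

\begin{lemma}[Haight~\cite{Ha}; Ruzsa~{\cite[Section~4]{Ru}}]\label{LeHaight}
For $D\ge1$ and $\delta>0$ there are $m\ge1$ and $\mathcal A\subseteq\Z/m\Z$ such that $\mathcal A-\mathcal A=\Z/m\Z$ and $|D\mathcal A|<\delta m$.
\end{lemma}

We also need a standard form of the generalized von Neumann inequality.

\begin{lemma}\label{LevN}
Let $T_0,\dots,T_m\in\Z^S$ be distinct, with $m\ge2$, and let $f_0,\dots,f_m$ be measurable functions on $\T$ bounded by $1$. For every $\mathbf k\in\Z^{S+1}$,
\[
\Bigl|\int_{\T^{S+1}}\e(-\mathbf k\cdot z)\prod_{i=0}^m f_i\bigl((1,T_i)\cdot z\bigr)\,dz\Bigr|\le\norm{f_0}_{U^m(\T)}.
\]
\end{lemma}

\begin{proof}
For $1\le i\le m$ choose an integer vector $v_i$ orthogonal to $(1,T_i)$ but not to $(1,T_0)$. Replace $z$ by $z+\sum y_iv_i$ and integrate over $y\in\T^m$. Apart from $f_0$, the integrand is a product of functions each of which omits some $y_i$. Apply~\eqref{eqbox}, and note that multiplication by a non-zero integer preserves the measure on $\T$.
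\end{proof}

\subsection{Equidistribution of Many Polynomials}

The point of the following lemma is that $\varepsilon_0$ does not depend on the number $K$ of polynomials.

\begin{lemma}\label{LeStructure}
For $D,S\ge1$ and $0<\alpha\le1/10$ there is $0<\varepsilon_0\le\alpha/10$ such that the following holds for every fixed $\varepsilon_1>0$ and large $R$. Let $K\ge1$, $L\ge R^{\varepsilon_1}$, $L^K\le R^{\varepsilon_0}$, and put $\Xi=\Z^K\cap[-L,L]^K$. Let $p(n,M)$ be a vector of $K$ real polynomials of degree at most $D$ in $(n,M)\in\Z\times\Z^S$, with $p(n,0)=0$. Then there are a subgroup $\Gamma\subseteq\Z^K$ and positive integers $q\le R^\alpha$ and $R_1\ge R^{1-\alpha}$, with $qR_1\le R^{1-\alpha/2}$, such that
\begin{equation}\label{eqStructure}
\sum_{\xi\in\Xi}\E_{n\in[R]}\bigl|\E_{M\in q\cdot[R_1]^S}\e(\xi\cdot p(n,M))-\mathbf 1_\Gamma(\xi)\bigr|\ll L^{-3/4}|\Gamma\cap\Xi|.
\end{equation}
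\end{lemma}

\begin{proof}
Let $C$ be given by Lemma~\ref{LeWeyl} for $2S+1$ variables. Put $c=1/(2C)$, $\beta=c/8$, $\varepsilon_0=\alpha\beta/10$ and $R_0=R^{1-\alpha/2}$. Note that $K$ is bounded. Write
\[
\xi\cdot p(n,M)=\sum_{f\ge0,\ \mathbf e\ne0}a_{f,\mathbf e}(\xi)\,n^fM^{\mathbf e}.
\]
We consider lattices $\Gamma$ obtained by intersecting $\Z^K$ with a subspace spanned by elements of $\Xi$. For these, $|\Gamma\cap\Xi|\asymp L^{\rk\Gamma}/\det\Gamma$. Call $(\Gamma,q,V)$ \emph{admissible} if $1\le q\le V$ are integers and
\[
\norm{q^{|\mathbf e|}a_{f,\mathbf e}(\xi)}\le|\xi|\,R^{-f}(V/R_0)^{|\mathbf e|}\qquad\text{for all $\xi\in\Gamma$ and all $f,\mathbf e$}.
\]
The triple $(\{0\},1,1)$ is admissible. Choose an admissible triple that maximizes
\[
L^{2\rk\Gamma}(\det\Gamma)^{-1}V^{-\beta}.
\]
Then $V\le L^{2K/\beta}\le R^{\alpha/5}$, so $q$ and $R_1=\lfloor R_0/(VL^2)\rfloor$ have the required sizes. Each $\xi\in\Gamma\cap\Xi$ contributes $O(1/L)$ to~\eqref{eqStructure}.

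For $\xi\in\Xi\setminus\Gamma$ let $\delta(\xi)$ be the corresponding summand, and let $L\le Y\le R^{1/10}$. If $\delta(\xi)\ge Y^{-c}$, then the Cauchy--Schwarz inequality and Lemma~\ref{LeWeyl} give $1\le k\le Y$ with
\begin{equation}\label{eqmajor}
\norm{kq^{|\mathbf e|}a_{f,\mathbf e}(\xi)}\le YR^{-f}R_1^{-|\mathbf e|}\qquad\text{for all }f,\mathbf e.
\end{equation}
We count such $\xi$ in two steps.

\emph{Frequencies with a given $k$.} Let $\xi_1,\dots,\xi_r\in\Xi\setminus\Gamma$ be a maximal family of solutions of~\eqref{eqmajor} that is linearly independent modulo $\R\Gamma$, and suppose that $r\ge1$. Put $\Gamma_1=\Gamma+\sum\Z\xi_i$, $\Gamma'=\Z^K\cap\R\Gamma_1$ and $u=[\Gamma':\Gamma_1]$. The projections of the $\xi_i$ orthogonal to $\Gamma$ span a parallelepiped of volume $v\ll L^r$, and
\[
G:=L^r\det\Gamma/\det\Gamma'=uL^r/v\gg u.
\]
For $\xi\in\Gamma'$ write $u\xi=\xi_0+\sum t_i\xi_i$ with $\xi_0\in\Gamma$ and $t_i\in\Z$. Cramer's rule gives $t_i\ll G|\xi|/L$, and hence $|\xi_0|\ll G|\xi|$. Therefore
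\[
\norm{kuq^{|\mathbf e|}a_{f,\mathbf e}(\xi)}\ll GY|\xi|\,R^{-f}R_1^{-|\mathbf e|}.
\]
Multiplying by $(ku)^{|\mathbf e|-1}$, we see that $(\Gamma',kuq,V')$ is admissible for some $V'\asymp GYL^2V$. By maximality $L^rG\ll(GYL^2)^\beta$, so $G\ll Y^{2\beta}L^{-3/4}$. This is impossible for $Y=L$. In general, the number of solutions in $\Xi\setminus\Gamma$ is at most
\begin{equation}\label{eqonek}
|\Gamma'\cap\Xi|\ll G\,|\Gamma\cap\Xi|\ll Y^{2\beta}L^{-3/4}|\Gamma\cap\Xi|.
\end{equation}

\emph{The number of values of $k$.} For each $\xi$ take the least $k$ satisfying~\eqref{eqmajor}, and let $\mathcal K$ be the set of these values. The point $(q^{|\mathbf e|}a_{f,\mathbf e}(\xi))_{f,\mathbf e}$ of the torus lies within $R^{-4/5}$ of a torsion point of order exactly $k$. Fix one such torsion point $\zeta_k$ for each $k\in\mathcal K$. Let $\ell$ be the largest integer with $Y^\ell\le R^{1/5}$, so that $\ell$ is bounded and $Y^\ell\ge R^{1/10}$. Distinct sums of $\ell$ points $\zeta_k$ are $R^{-2/5}$-separated, and each lies within $\ell R^{-4/5}$ of the image of an element of the sumset $\ell\Xi$. Hence there are $O(R^{\varepsilon_0})$ such sums.

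Suppose that $|\mathcal K|>Y^\beta$. Choose $k_0$ maximizing $k_0^{\beta/2}\#\{k\in\mathcal K:k_0\mid k\}$, and put $\mathcal K'=\{k:k_0k\in\mathcal K\}$. Then $|\mathcal K'|\ge Y^{\beta/2}$, and any integer $u$ divides a proportion at most $u^{-\beta/2}$ of $\mathcal K'$. Fix a small $\delta>0$. By the divisor bound, at least half of the tuples $(k_1,\dots,k_\ell)$ from $\mathcal K'$ have all pairwise greatest common divisors at most $R^\delta$. If $o$ is the order of $\sum_i\zeta_{k_0k_i}$, then $k_i\mid o\prod_{j\ne i}k_j$. Thus $k_i$ is a divisor of $o$ times an integer at most $R^{\ell\delta}$, and each $o$ arises from $O(R^{2\ell^2\delta})$ of these tuples. We obtain $\gg R^{\beta/20-2\ell^2\delta}$ distinct sums, a contradiction for small $\delta$. So $|\mathcal K|\le Y^\beta$.

By~\eqref{eqonek}, the number of $\xi\in\Xi\setminus\Gamma$ with $\delta(\xi)\ge Y^{-c}$ is $O(Y^{3\beta}L^{-3/4}|\Gamma\cap\Xi|)$, and it is zero for $Y=L$. Since $3\beta<c$, we can sum over dyadic $Y$. The remaining $\xi$ contribute $O(R^{\varepsilon_0-c/10})=O(1/L)$.
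\end{proof}

\subsection{Relations Between Blocks of Digits}

Fix $A\ge1$ and $0<\kappa\le1/40$, and put $\LL=\log_bR$. Let $c,c',j_0$ be integers. We say that $c$ is \emph{linked to $c'$ at $j_0$} if
\begin{equation}\label{eqlink}
\norm{k_0cb^{-j_0}+kc'b^{-j}}\le R^{-1/2}
\end{equation}
for some integers $0<|k_0|\le R^\kappa$, $|k|\le R^\kappa$ and $0\le j\le2A\LL$. We call $c$ \emph{degenerate at $j_0$} if this happens with $c'=c$ and $k_0b^{-j_0}+kb^{-j}\ne0$. From the definition we see that
\begin{equation}\label{eqarcs}
\parbox{0.82\textwidth}{for given $c'$, being linked to $c'$ at $j_0$ confines $cb^{-j_0}\bmod1$ to a union of at most $R^{4\kappa}$ arcs of length $R^{-1/2}$.}
\end{equation}

For $R^3\le Z\le R^{A/d}$ let $\mathcal J=\{j_0:R\le b^{j_0}\le Z^d/R\}$. An integer $z\in[-Z,Z]$ is \emph{regular} if $a_dz^d$ is degenerate at no $j_0\in\mathcal J$.

\begin{lemma}\label{LeRegular}
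Let $\kappa$ be sufficiently small in terms of $A$ and $d$.
\begin{enumerate}
\item[(a)] All but $O(ZR^{-\kappa})$ integers in $[-Z,Z]$ are regular.
\item[(b)] For given $c'$, only $O(R^3)$ integers $z\in[-Z,Z]$ are such that $a_dz^d$ is linked to $c'$ at every $j_0\in\mathcal J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are $O(R^{2\kappa}\LL^2)$ numbers $\xi=k_0b^{-j_0}+kb^{-j}\ne0$ to consider. Suppose that $\norm{\xi a_dz^d}\le R^{-1/2}$ for more than $ZR^{-4\kappa}$ values $z\in[Z]$. By the Erd\H os--Tur\'an inequality and Lemma~\ref{LeWeyl}, there is $1\le q\le R^{1/4}$ with $\norm{q\xi}\le R^{1/4}Z^{-d}$.

If $b^j>b^{j_0}R^{2\kappa}$, then $\frac12b^{-j_0}\le|q\xi|\le\frac12$, which contradicts this bound. Otherwise $q\xi$ has denominator at most $Z^dR^{2\kappa-1}$, so it must be an integer. But $0<|q\xi|<1$ if $b^j\ge R^{1/2}$. If $b^j<R^{1/2}$, then $b^jq\xi\equiv qk_0b^{j-j_0}\not\equiv0\bmod1$. This proves (a).

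(b) By~\eqref{eqarcs}, each $j_0\in\mathcal J$ leaves $O(R^{4\kappa})$ possibilities for the $\lfloor\LL/2\rfloor$ digits of $|a_dz^d|$ just below position $j_0$. At most $3A$ such blocks cover all but $2\LL+O(1)$ of the digits. Hence there are $O(R^{2+12A\kappa})$ values of $z$.
\end{proof}

\subsection{Elimination of Digits}

\begin{proposition}\label{PrCorr}
Fix $A,\kappa$ as above, and integers $D\ge1$ and $r\ge0$. For $0\le i\le r$ let $g_i\in\{g,\overline g\}$, and let $Q_i\in\Z[X]$ have degree at most $D$ and satisfy $0\le Q_i\le R^A$ on $[R]$. Let $c_i$ be the coefficient of $X^D$ in $Q_i$. Suppose that there is an integer $j_0\in[\LL,A\LL]$ at which $c_0$ is not degenerate and is linked to none of $c_1,\dots,c_r$. Then, for every real polynomial $\phi$ of degree at most $A$,
\[
\E_{n\in[R]}\,\e(\phi(n))\prod_{i=0}^rg_i(Q_i(n))\ll R^{-\eta}.
\]
Here $\eta>0$ and the implied constant depend only on $b,g,A,\kappa,D,r$.
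\end{proposition}

\begin{proof}
We may assume that $g_0=g$.

\emph{Step 1: parameters.} Put $S=(r+2)\lceil20A/\kappa\rceil$, and take $\varepsilon_0$ from Lemma~\ref{LeStructure} with $\alpha=\kappa/4$. By Lemma~\ref{LeWeyl} we can decrease $\varepsilon_0$ so that the following holds.
\begin{itemize}
\item[(W)] Suppose that a real polynomial of degree at most $D$, in at most $S+1$ variables, has a non-constant monomial whose coefficient $a$ satisfies $\norm{ka}>R^{-1/2}$ for $1\le k\le R^{\kappa/8}$. Then its exponential has average $O(R^{-4\varepsilon_0})$ on every box $\prod[N_i]$ with $N_i\ge R^{3/4}$.
\end{itemize}
Apply Lemma~\ref{LeHaight} with $\delta=\varepsilon_0/(3DS^D)$, and represent $\mathcal A$ inside $\{0,\dots,m-1\}$. Put $s=S|\mathcal A|$. Let $c$ be the exponent of Proposition~\ref{PrGowers} for the norm $U^{2^s-1}$, and choose an integer $N$ with $cN\ge(m+3)S+1$. Finally put
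\[
w=\Bigl\lfloor\frac{\varepsilon_0\LL}{2^sD(N+m+5)}\Bigr\rfloor,\qquad B=b^w,\qquad\rho=Nw,\qquad L=B^3.
\]

\emph{Step 2: blocks.} For $t\in\Z$ let $\theta_{i,t}(n)=Q_i(n)b^{-j_0}B^{-t}$. For $n\in[R]$ we have
\[
g(Q_i(n))=\prod_{0<j_0+tw\le2A\LL}\gamma_w(\theta_{i,t}(n)).
\]
We call the pairs $(i,t)$ occurring here \emph{blocks}. Their number is bounded. The blocks $(0,t)$ with $-N<t\le0$ are \emph{special}, and their product is $\gamma_\rho(\theta(n))$, where $\theta=\theta_{0,0}$. Divide the other blocks into $S$ possibly empty \emph{stretches}. Each stretch has the form $\{i\}\times[t_1,t_2]$ and contains at most $\kappa\LL/(4w)$ blocks.

Let $\tilde\gamma$ be the Fej\'er mean of $\gamma_\rho$ of degree $b^\rho B$. It is bounded by $1$, and its Gowers norms do not exceed those of $\gamma_\rho$. We have $\tilde\gamma(y)=\gamma_\rho(y)+O(B^{-1/2})$ unless $\norm{b^\rho y}\le B^{-1/2}$. Since $c_0$ is not degenerate, (W) and the Erd\H os--Tur\'an inequality show that $\norm{b^\rho\theta(n)}\le B^{-1/2}$ for only $O(RB^{-1/2})$ values $n\in[R]$. It is therefore enough to bound $\E_{n\in[R]}f(n)$, where
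\[
f(n)=\e(\phi(n))\,\tilde\gamma(\theta(n))\prod_{(i,t)\text{ not special}}\gamma_w(\theta_{i,t}(n))^{\pm1}\qquad(n\in\Z),
\]
with the signs determined by the $g_i$.

\emph{Step 3: a weight.} We attach a variable $M_\iota$ to each stretch $\iota\in[S]$. For $h=(h_{\iota,a})\in\Z^{[S]\times\mathcal A}=\Z^s$ define $T(h)\in\Z^S$ by
\[
T(h)_\iota=\sum_{a\in\mathcal A}h_{\iota,a}B^a.
\]
We are going to shift $n$ by $M\cdot T(h)$. Let $p(n,M)$ be the list of all polynomials
\begin{equation}\label{eqconstraints}
\frac1{\nu!}\theta^{(\nu)}_{i,t'}(n)\,M_\iota M_{\iota_2}\cdots M_{\iota_\nu}.
\end{equation}
Here $\iota$ is a non-empty stretch $\{i\}\times[t_1,t_2]$, we have $1\le\nu\le D$ and $\iota_2,\dots,\iota_\nu\in[S]$, and
\[
t_1-\nu m\le t'\le t_2,\qquad -t'\bmod m\in\nu\mathcal A.
\]
Since $|\nu\mathcal A|\le|D\mathcal A|<\delta m$, the list has length $K\le\delta DS^D\LL/w$. Thus $L^K\le R^{\varepsilon_0}$, and Lemma~\ref{LeStructure} provides $\Gamma,q,R_1$. From now on $n$ is averaged over $[R]$ and $M$ over $q\cdot[R_1]^S$. Taylor's formula and the identity $B^a\theta_{i,t}=\theta_{i,t-a}$ give
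\begin{equation}\label{equnipotent}
p(n+M\cdot T(h),M)=U_h\,p(n,M),
\end{equation}
where $U_h$ is a unipotent integer matrix with entries $O(1+|h|^D)$.

Put $L_0=L^{1-1/(4K)}$ and $Y=\lfloor B^{1/(20DK)}\rfloor$. Fix a smooth even function $\psi\ge0$, supported in $[-1,1]$, with $\widehat\psi\ge0$ and $\widehat\psi(0)=1$. Define
\[
\Psi(y)=\prod_{k\le K}L_0\psi(L_0\norm{y_k}),\qquad
W=\sum_{\xi\in\Gamma\cap\Xi}\widehat\Psi(\xi),\qquad
\varpi(n,M)=\frac{\Psi(p(n,M))}W.
\]
Then $0\le\widehat\Psi\le1$, $W\ge1$ and $\varpi\ll R^{\varepsilon_0}$. Cover $\Xi$ by $O((L/L_0)^K)$ boxes whose side is a small multiple of $L_0$. Taking differences within a box shows that $W\gg L^{-1/4}|\Gamma\cap\Xi|$.

Let $|h|_\infty\le2Y^2$. The Fourier coefficients of $\Psi\circ U_{-h}$ are a permutation of those of $\Psi$. Those outside $\Xi$ have sum $O(1/R)$, because $L/Y^{2D}\ge L_0B^{1/(2K)}$. By~\eqref{eqStructure} and~\eqref{equnipotent} there are constants $W_h$, with $W_0=1$, such that
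\[
\E_n\bigl|\E_M\varpi(n-M\cdot T(h),M)-W_h\bigr|\ll L^{-1/2}.
\]
Since $M\cdot T(h)\ll R^{1-\kappa/8}B^m$, translating $n$ by $M\cdot T(h)$ changes an average weighted by $\varpi$ by $O(1/L)$. It follows first that $W_h=1+O(L^{-1/2})$, and then that
\begin{equation}\label{eqshift}
\E_nf(n)=\E_{n,M}\,\varpi(n,M)\,\E_{h\in[Y^2]^s}\E_{u\in[Y]^s}f\bigl(n+M\cdot T(h+u)\bigr)+O(L^{-1/2}).
\end{equation}

\emph{Step 4: removing the blocks that are not special.} We have $\E_{n,M}\varpi\ll1$. Applying H\"older's inequality and~\eqref{eqbox} to~\eqref{eqshift}, we get
\begin{equation}\label{eqcube}
|\E_nf(n)|^{2^s}\ll\E_{h,u^0,u^1}\E_{n,M}\,\varpi(n,M)\prod_{\omega\in\{0,1\}^s}\cj^{|\omega|}f(n+M\cdot T_\omega)+\frac1Y,
\end{equation}
where $T_\omega=T(h+u^\omega)$. The phase $\phi$ cancels from the product, since $s>A$.

Fix $(n,M)$ with $\varpi(n,M)\ne0$, and a block $(i,t)$ in the stretch $\iota$. As $\mathcal A-\mathcal A=\Z/m\Z$, there is $a\in\mathcal A$ with $a-t\in\mathcal A$ modulo $m$. Expand $\theta_{i,t}(n+M\cdot T(h))$ as a polynomial in $h$. The coefficient of any monomial containing $h_{\iota,a}$ is a bounded integer multiple of one of the numbers~\eqref{eqconstraints}, so it is within $O(1/L_0)$ of an integer.

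Hence, when the other coordinates of $h$ are fixed and $|h|_\infty\le2Y^2$, this expression is congruent modulo $1$ to a constant plus a real polynomial in $h_{\iota,a}$. That polynomial has degree at most $D$ and size $O(Y^{2D}/L_0)=o(1/B)$. The jumps of $\gamma_w$ are $1/B$ apart, so the value of the block changes at no more than $D$ points as $h_{\iota,a}$ varies. The factors of this block in~\eqref{eqcube} therefore cancel in pairs, unless $h_{\iota,a}$ is within $Y$ of one of $O(1)$ points determined by the other variables. This has probability $O(1/Y)$.

With the same error we may assume that $u^0$ and $u^1$ differ in every coordinate. Then the vectors $T_\omega$ are distinct, and $|T_\omega|_\infty\le B^m$. It remains to estimate, for fixed $T_\omega$ of this kind,
\[
J=\E_{n,M}\,\varpi(n,M)\prod_\omega\cj^{|\omega|}\tilde\gamma\bigl(\theta(n+M\cdot T_\omega)\bigr).
\]

\emph{Step 5: the special blocks.} Expanding $\tilde\gamma$, we write the last product as a combination of $O(R^{\varepsilon_0})$ phases
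\[
\e\Bigl(\sum_\omega v_\omega\theta(n+M\cdot T_\omega)\Bigr),\qquad|v_\omega|\le b^\rho B,
\]
with bounded coefficients. Let $G_{\mathbf k}(n,M)$ be the part in which $\sum v_\omega(1,T_\omega)=\mathbf k=(k_0,\dots,k_S)$. Only $|\mathbf k|\ll b^\rho B^{m+1}$ occur. By orthogonality, $G_{\mathbf k}(n,M)$ is an integral as in Lemma~\ref{LevN}, formed with translates of $\tilde\gamma$ and its conjugate. Hence
\begin{equation}\label{eqGk}
G_{\mathbf k}(n,M)\ll b^{-c\rho}\le B^{-(m+3)S-1}.
\end{equation}
Call $\mathbf k$ \emph{exceptional} if $k_0=0$ and, for every $\iota\in[S]$, either $|k_\iota|\le2LB^m$ or $b^\rho\mid k_\iota$. There are $O(B^{(m+3)S})$ exceptional vectors, and by~\eqref{eqGk} they contribute $O(1/B)$ to $J$.

For the other $\mathbf k$ we also expand $\varpi$, using the frequencies $\xi\in\Xi$. This gives $O(R^{2\varepsilon_0})$ polynomial phases in $(n,M)$ and an error $O(R^{\varepsilon_0-1})$. We claim that (W) applies to each phase after the substitution $M=qM'$.

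The coefficient of $n^D$ is $k_0c_0b^{-j_0}$, which settles the case $k_0\ne0$. Otherwise choose $\iota$ with $|k_\iota|>2LB^m$ and $b^\rho\nmid k_\iota$. Among the polynomials~\eqref{eqconstraints}, only those with this $\iota$ and with $\nu=1$ contain the monomial $n^{D-1}M_\iota$. Its coefficient is therefore
\[
D\bigl(k_\iota c_0b^{-j_0}+k'c_ib^{-j}\bigr),\qquad j=j_0+t_2w,\qquad|k'|\le2LB^{t_2-t_1+m},
\]
where $k'$ is an integer, and the second term is absent for an empty stretch. Both $|k_\iota|$ and $|k'|$ are at most $R^{\kappa/3}$, and $q\le R^{\kappa/4}$. By the hypothesis on $j_0$, we can thus apply (W) unless $i=0$ and $k_\iota=-k'B^{-t_2}$. In that case either $t_1\ge1$, which gives $|k_\iota|\le2LB^m$, or $t_2\le-N$, which gives $b^\rho\mid k_\iota$. Both are excluded, and the claim follows.

We conclude that $J\ll1/B+R^{-2\varepsilon_0}$. Hence $|\E_nf(n)|^{2^s}\ll1/Y$, and $Y$ exceeds a fixed positive power of $R$.
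\end{proof}

\section{Multilinear sums in short intervals}\label{secMulti}

In this section $0<\varepsilon\le1/100$ and $H\asymp x^{5/9+\varepsilon}$. We put
\[
I=(x,x+H],\qquad\Delta=H/x,\qquad F(n)=g(P(n))\e(\phi(n)).
\]
We write $U\lesssim V$ for $|U|\le x^{o(1)}V$. A sequence $f$ has \emph{size $Y$} if it is supported on integers $y\asymp Y$ and $f\lesssim1$. It is \emph{smooth} if moreover $f(y')-f(y)\lesssim|y'-y|/Y$.

\begin{proposition}\label{PrTypes}
Let $f$ be one of the following Dirichlet convolutions. In each case $f_i$ has size $Y_i$ for $i\ge1$, and the product of all the sizes is $\asymp x$.
\begin{enumerate}
\item[(I)] $f_1*f_2$, where $f_2$ is smooth and $Y_2\gg x^{5/9}$.
\item[(II)] $f_0*f_1*f_2$, where $f_0$ has size $N$, and either $N=1$ and $Y_1,Y_2\gg x^{4/9}$, or $N\ll x^{2/9}$ and $Y_1,Y_2\ll x^{4/9}$.
\item[(III)] $f_1*f_2*f_3$, where $f_2,f_3$ are smooth and $x^{2/9}\ll Y_1,Y_2,Y_3\ll x^{4/9}$.
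\end{enumerate}
Then $\Sigma:=\sum_{n\in I}f(n)F(n)\ll Hx^{-\eta}$.
\end{proposition}

The proof occupies the rest of the section. We take $R=\lfloor x^{\varepsilon/100}\rfloor$ and $A=200d/\varepsilon+3d'$, and we fix $\kappa$ as in Lemma~\ref{LeRegular}. Proposition~\ref{PrCorr} will be applied to polynomials $P(n(h))$, where $n(h)$ is an integer polynomial with $n(h)\asymp x$ for $h\in[R]$. If $n(h)$ has leading coefficient $z$, then $P(n(h))$ has leading coefficient $a_dz^d$.

\subsection{Sums of Type I}
Put $V=H/(Y_1R^2)$. We shift the smooth variable $m$ by $vh$, with $v\in[V]$ and $h\in[R]$, and obtain
\[
\Sigma\lesssim\frac HR+\sum_{l\asymp Y_1}\ \sum_{m:\,lm\in I}\E_{v\in[V]}\bigl|\E_{h\in[R]}F(lm+lvh)\bigr|.
\]
By Lemma~\ref{LeRegular}(a) with $Z\asymp Y_1V$ and the divisor bound, $lv$ is regular for all but $\lesssim Y_1VR^{-\kappa}$ pairs $(l,v)$. For regular $lv$ we apply Proposition~\ref{PrCorr} with $r=0$. Each $l$ has $O(H/Y_1)$ values of $m$, so case (I) follows.

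\subsection{Covering by Segments}

Let $k=2$ in case (II). In case (III) let $k=3$ and $N=1$, and let $f_0$ be the indicator function of $\{1\}$. A \emph{point} is a tuple of integers $(n,y)=(n,y_1,\dots,y_k)$ with $n$ in the support of $f_0$, with $y_i\asymp Y_i$, and with $ny_1\cdots y_k\in I$. We let the range of $y_i$ extend by a factor $2$ beyond the support of $f_i$ on both sides. There are $\lesssim H$ points. Put
\[
\sigma=\Delta/R^2,\qquad\tau=\sqrt\Delta/R^2,\qquad\Omega=\sigma\tau^{k-1}x/N.
\]
In both cases $\Omega\gg x^{1/9}$ and $R/\tau=o(Y_i)$. For real $y$ with $y_i\asymp Y_i$ define the parallelepipeds
\begin{align*}
\mathcal C_y&=\Bigl\{V\in\R^k:\Bigl|\sum_iV_i/y_i\Bigr|\le\sigma,\quad|V_i/y_i|\le\tau\ \ (2\le i\le k)\Bigr\},\\
\mathcal B_y&=\Bigl\{V\in\R^k:\Bigl|\sum_iV_i/y_i\Bigr|\le\sigma,\quad(2i-3)\tau\le V_i/y_i\le(2i-2)\tau\ \ (2\le i\le k)\Bigr\}.
\end{align*}
Both have volume $\asymp\Omega$. Since $\tau^2=\sigma/R^2$, they vary slowly with $y$. Indeed, if $y'\in y+O(R)\mathcal C_y$, then on bounded dilates of $\mathcal C_y$ the defining linear forms at $y$ and $y'$ differ by $O(\sigma/R)$. Moreover $\prod y_i'=(1+O(\Delta/R))\prod y_i$.

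Let $\mathcal C_y^\circ$ be the polar body of $\mathcal C_y$, and let
\[
\wid(y)=\min_{p\in\Z^k\setminus\{0\}}\ \max_{V\in\mathcal C_y}|p\cdot V|
\]
be its first minimum. A point is \emph{good} if $\wid(y)\ge R$. If $\wid(y)\gg R$, then by Mahler's transference theorem $O(1/R)\mathcal C_y$ contains a fundamental domain of $\Z^k$. Consequently
\begin{equation}\label{eqlattice}
|\mathcal B_y\cap\Z^k|=(1+O(1/R))\,2\sigma\tau^{k-1}y_1\cdots y_k.
\end{equation}
This remains true if the bounds defining $\mathcal B_y$ are multiplied by factors $1+O(1/R)$.

\begin{lemma}\label{LePoints}
\begin{enumerate}
\item[(a)] Only $O(H/R)$ points have $\wid(y)\le2R$.
\item[(b)] Let $V\in\Z^k\setminus\{0\}$ satisfy $t:=\max|V_i|/Y_i\ll\sqrt\Delta$, and let $s\ge\sigma$. For given $n$, the number of good points with $|\sum V_i/y_i|\le s$ is $O(Hs/(Nt))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Poisson summation, with a majorant whose Fourier transform is supported in $\mathcal C_{y'}^\circ$, shows that $y'+2\mathcal C_{y'}$ contains $O(\Omega\,|\Z^k\cap\mathcal C_{y'}^\circ|)$ lattice points. Let $\mathcal Y$ be a set of points with a given $n$, and let $\mathcal Y^+=\bigcup_{y\in\mathcal Y}(y+\mathcal C_y)$. Double counting gives
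\begin{equation}\label{eqvolume}
|\mathcal Y|\ll\int_{\mathcal Y^+}|\Z^k\cap\mathcal C_{y'}^\circ|\,dy'.
\end{equation}
On $\mathcal Y^+$ we have $\prod y_i'=(1+O(\Delta))x/n$, and this condition defines a region of volume $O(H/N)$.

(a) Here $4R\,\mathcal C_{y'}^\circ$ contains a non-zero lattice point for each $y'\in\mathcal Y^+$. So the integrand is at most twice the number of such points $p$. They satisfy
\[
|p_1y_1'|\le4R/\sigma,\qquad|p_iy_i'-p_1y_1'|\le4R/\tau.
\]
As $R/\tau=o(Y_i)$, all $p_i$ are non-zero, and $|p_i|Y_i\asymp T$ for a common dyadic $T\ll R/\sigma$. There are $O(T^kN/x)$ such $p$. Each fixes the ratios $y_i'/y_1'$ to relative accuracy $O(R/(\tau T))$, and so confines $y'$ to a set of volume $O((H/N)(R/(\tau T))^{k-1})$. Summing over $T$ and $n$, we obtain $O(HR^k/\Omega)$ points.

(b) Here the integrand is $1$, and $\sum V_i/y_i'\ll s+t\tau\ll s$ on $\mathcal Y^+$. Let $|V_i|/Y_i=t$. If no $V_j$ has the sign opposite to $V_i$, then $\mathcal Y$ is empty or $s\gg t$, and the bound is clear. Otherwise take such a $j$. Along the curves $(y_i'e^u,y_j'e^{-u})$, which preserve the product, the sum is monotone with derivative $\gg t$ in modulus. Hence $\mathcal Y^+$ has volume $O(Hs/(Nt))$.
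\end{proof}

A \emph{segment} is a triple $e=(n,y,V)$, where $(n,y)$ is a good point and $V\in\mathcal B_y\cap\Z^k$. We write
\[
n_e(h)=n\prod_i(y_i+hV_i),\qquad z_e=nV_1\cdots V_k,\qquad c_e=a_dz_e^d,\qquad\beta_i(e)=V_i/y_i.
\]
There are $\lesssim E:=H\Omega$ segments. We have $|\beta_i(e)|\asymp\tau$ for all $i$, and we fix $Z\asymp x\tau^k$ such that $|z_e|\le Z$ for all $e$.

\begin{lemma}\label{LeSegments}
There are coefficients $\lambda_e\lesssim1$ such that
\[
\Sigma-\frac1\Omega\sum_e\lambda_e\,\E_{h\in[R]}F(n_e(h))\prod_{i=1}^kf_i(y_i+hV_i)\lesssim\frac HR.
\]
Moreover, $z_e$ is regular for all but $\lesssim ER^{-\kappa}$ segments.
\end{lemma}

\begin{proof}
Take $\lambda_e=nf_0(n)/(2N)$ and fix $h$. For a tuple $(n,y')$ in the support of the coefficients, count the segments $(n,y,V)$ with $y+hV=y'$. If there is one, then $\wid(y')\ge R/2$ and $n\prod y_i'$ is within $O(H/R)$ of $I$. By the slow variation of $\mathcal B_y$ and~\eqref{eqlattice}, the count is then at most $(1+O(1/R))\,2N\Omega/n$.

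The corresponding lower bound holds if $\wid(y')\ge2R$ and $n\prod y_i'$ lies in $I$ at distance at least $CH/R$ from the endpoints, with $C$ a large constant. Indeed, every lattice point $V$ of a slightly shrunken $\mathcal B_{y'}$ then gives a segment. The remaining tuples number $\lesssim H/R$, by Lemma~\ref{LePoints}(a) and the divisor bound. This proves the first assertion.

By Lemma~\ref{LePoints}(b), each pair $(n,V)$ belongs to $\ll H\sigma/(N\tau)\asymp E/Z$ segments. The second assertion follows from Lemma~\ref{LeRegular}(a) and the divisor bound.
\end{proof}

We may discard any set of $O(Ex^{-\eta})$ segments, and we discard those with irregular $z_e$. At the cost of a factor $x^{o(1)}$ we assume that all coefficients are bounded by $1$. We call $v_i(e)=(y_i,V_i)$ the $i$-th \emph{vertex} of $e$. There are $O(Y_i^2\tau)$ such vertices, and we put
\[
d_i=E/(Y_i^2\tau).
\]

\subsection{Sums of Type III}

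By smoothness we can replace $f_i(y_i+hV_i)$ by $f_i(y_i)$ for $i=2,3$, and absorb these values into $\lambda_e$. Since $Y_2Y_3\gg x^{5/9}$, we have
\begin{equation}\label{eqd1}
d_1\asymp(Y_2Y_3)^2\Delta^{5/2}R^{-4}\gg R^{100}\bigl(x^\varepsilon+Y_2Y_3\Delta^{3/2}\bigr).
\end{equation}

Let $m(e)$ be the number of segments with the same $y_1$ and $V$ as $e$. For two such segments, with points $y\ne y'$, the sums $\beta_2+\beta_3$ differ by $O(\sigma)$ and the products $\beta_2\beta_3$ differ by $O(\tau^2\Delta)$. As $\beta_3-\beta_2\ge\tau$, the values of each $\beta_i$ differ by $O(\sigma)$. Thus $U=y'-y=(0,U_2,U_3)$ satisfies $t:=\max|U_i|/Y_i\ll\sqrt\Delta$. Comparing $y_2y_3$ with $y_2'y_3'$, we also get $U_2/y_2+U_3/y_3\ll\Delta$.

A dyadic range of $t$ contains $O(t^2Y_2Y_3+tx^{4/9})$ vectors $U$. By Lemma~\ref{LePoints}(b), each occurs for $O(H\Delta/t)$ good points, and each good point carries $O(\Omega)$ segments. Hence
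\[
\sum_em(e)\lesssim E\bigl(x^\varepsilon+Y_2Y_3\Delta^{3/2}\bigr).
\]
By~\eqref{eqd1} we may discard the segments with $m(e)>d_1R^{-10}$. We then discard those whose first vertex belongs to fewer than $d_1/R$ remaining segments.

Let $e,e'$ be independent uniformly chosen segments with a given first vertex. For fixed $e'$, Lemma~\ref{LeRegular}(b) shows that the pair $P(n_e(h))$, $P(n_{e'}(h))$ satisfies the hypothesis of Proposition~\ref{PrCorr} unless $z_e$ takes one of $O(R^3)$ values. Each value arises from $\lesssim1$ vectors $V$, so the exception has probability $\lesssim R^{-6}$. Therefore
\[
\E_h\bigl|\E_e\lambda_eF(n_e(h))\bigr|^2\ll x^{-\eta}.
\]
The factor $f_1(y_1+hV_1)$ depends only on $h$ and the vertex. Summing over the vertices proves case (III).

\subsection{Sums of Type II}

Now there are unknown coefficients at both vertices. We first show that the segments at a vertex are well spread. Let $\{i,i'\}=\{1,2\}$ and $s=\sigma R^{-1/2}$. Call $e$ \emph{$i$-heavy} if more than $d_iR^{-3/8}$ segments $e'$ satisfy $v_i(e')=v_i(e)$ and $|\beta_{i'}(e')-\beta_{i'}(e)|\le s$.

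\begin{lemma}\label{LeHeavy}
There are $O(E/R)$ $i$-heavy segments.
\end{lemma}

\begin{proof}
Write $(l,m,v)=(y_i,y_{i'},V_{i'})$ and $(L,M)=(Y_i,Y_{i'})$, so that $d_i\asymp H\sigma M/L$. Fix a Schwartz function $\psi\ge0$ that is at least $1$ on a sufficiently long interval about $0$ and has $\widehat\psi$ supported in $[-1,1]$. By Poisson summation,
\[
\mathcal N(l,\alpha):=\sum_{\substack{m\asymp M,\ n\asymp N\\lmn\in I}}\ \sum_{v\in\Z}\psi\Bigl(\frac{v-m\alpha}{Ms}\Bigr)
=Ms\sum_{\substack{m\asymp M,\ n\asymp N\\lmn\in I}}\ \sum_{|u|\le U}\widehat\psi(uMs)\e(-um\alpha),
\]
where $U=1/(Ms)$. The terms with $u=0$ contribute $\lesssim MsH/L\asymp d_iR^{-1/2}$. Let $\mathcal N^*$ be the sum of the other terms.

If $e$ is $i$-heavy and $|\alpha-v/m|\le s$, then $\mathcal N(l,\alpha)\ge d_iR^{-3/8}$, and so $\mathcal N\ll R^{3/8}|\mathcal N^*|^2/d_i$. Each quadruple $(l,m,n,v)$ belongs to $O(1+L\Delta)$ segments. Thus the number of $i$-heavy segments is
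\begin{equation}\label{eqheavy}
\ll\frac{(1+L\Delta)R^{3/8}}{s\,d_i}\sum_l\int_{|\alpha|\le3\tau}|\mathcal N^*(l,\alpha)|^2\,d\alpha
\ll\frac{(1+L\Delta)R^{3/8}M^2s\tau}{d_i}\,\mathcal X.
\end{equation}
Here the integral is bounded by inserting a Fej\'er kernel, and $\mathcal X$ counts the solutions of
\[
lmn\in I,\qquad lm'n'\in I,\qquad0<|u|,|u'|\le U,\qquad|um-u'm'|\le1/\tau.
\]
If $U<1$, then $\mathcal X=0$. This covers the first alternative in (II). We may therefore assume that $M\Delta\le R^{5/2}$, $L\ll x^{4/9}$ and $N\ll x^{2/9}$, and hence that $M\gg x^{1/3}$.

For a solution we have $mn-m'n'\ll MN\Delta$. The identity
\[
m(un'-u'n)=n'(um-u'm')+u'(m'n'-mn)
\]
then gives $un'-u'n\ll N/(M\tau)$. Fix $q=\gcd(n,n')$. By the divisor bound there are
\[
\lesssim\frac{UN}q\Bigl(1+\frac N{qM\tau}\Bigr)
\]
choices for $(u,n',u',n)$. For each of them, $mn-m'n'$ takes $O(1+MN\Delta/q)$ values, and each value comes from $O(Mq/N)$ pairs $(m,m')$. Finally $l$ takes $O(1+L\Delta)=O(x^\varepsilon)$ values. Summing over $q\ll N$, we find
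\[
\mathcal X\lesssim x^\varepsilon\,\frac Ns\Bigl(1+M\Delta+\frac{N\Delta}\tau\Bigr)\ll x^{3\varepsilon/2}R^2\,\frac Ns.
\]
Since $E=d_iL^2\tau$ and $H\sigma\asymp x^{1/9+2\varepsilon}R^{-2}$, the quantity~\eqref{eqheavy} is
\[
\lesssim E\,x^{5\varepsilon/2}R^3N(H\sigma)^{-2}\ll E\,x^{-3\varepsilon/2}R^7.\qedhere
\]
\end{proof}

We discard the heavy segments and regard the others as the edges of a bipartite multigraph, with $e$ joining $v_1(e)$ to $v_2(e)$. We repeatedly delete vertices of the $i$-th kind that have degree less than $d_iR^{-1/8}$. This removes $O(ER^{-1/8})$ edges in total. If no edge remains, we are done. Otherwise, at each remaining vertex of the $i$-th kind, an interval of length $s$ contains $\beta_{i'}(e)$ for a proportion at most $R^{-1/4}$ of the edges.

Choose $j_0\in\mathcal J$ with $b^{j_0}\asymp Z^d\sqrt\Delta$. Since $z_e=(1+O(\Delta))\,x\beta_1\beta_2$, we have
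\[
c_eb^{-j_0}=a_db^{-j_0}(x\beta_1\beta_2)^d+O(\sqrt\Delta).
\]
At a vertex, $\beta_i$ is fixed and $\beta_{i'}$ lies in an interval of length $2\sigma$. On this interval the derivative of the main term has modulus $\asymp1/\sigma$. So an arc of length $R^{-1/2}$ for $c_eb^{-j_0}$ confines $\beta_{i'}$ to $O(1)$ intervals of length $s$. By~\eqref{eqarcs}, for every vertex, every integer $c'$, and a uniformly chosen edge $e$ at that vertex,
\begin{equation}\label{eqspread}
\mathbb P(c_e\text{ is linked to }c'\text{ at }j_0)\le R^{-1/8}.
\end{equation}

Give each vertex class $\mathcal V_i$ the probability measure proportional to the degree. Put $a_h(y_1,V_1)=f_1(y_1+hV_1)$, and define $T_h:L^2(\mathcal V_1)\to L^2(\mathcal V_2)$ by
\[
T_ha(v)=\E_{e:\,v_2(e)=v}\,\lambda_eF(n_e(h))\,a(v_1(e)).
\]
By Lemma~\ref{LeSegments} it suffices to prove that $\E_h\norm{T_ha_h}_2\ll x^{-\eta}$.

Fix an even $\ell$ with $R^{\ell/8}\ge x^3$. Let $\pi=(e_1,\dots,e_\ell)$ be the stationary random walk on the graph, with first vertex $v\in\mathcal V_1$ and last vertex $v'\in\mathcal V_1$. Put $\Pi_h(\pi)=\prod_j\cj^{j-1}\bigl(\lambda_{e_j}F(n_{e_j}(h))\bigr)$. Since $\norm{a_h}_2\le1$, the spectral theorem and Jensen's inequality give
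\[
\norm{T_ha_h}_2^\ell\le\bigl\langle(T_h^*T_h)^{\ell/2}a_h,a_h\bigr\rangle=\E_\pi\,a_h(v)\overline{a_h(v')}\,\Pi_h(\pi).
\]
Let $\pi'$ be a conditionally independent copy of $\pi$, given $(v,v')$. By the Cauchy--Schwarz inequality in $(v,v')$,
\begin{equation}\label{eqwalks}
\bigl(\E_h\norm{T_ha_h}_2\bigr)^{2\ell}\le\E_{\pi,\pi'}\bigl|\E_h\Pi_h(\pi)\overline{\Pi_h(\pi')}\bigr|.
\end{equation}

We exclude two events, with all links taken at $j_0$. The first is that $c_{e_j}$ is linked to $c_{e_{j'}}$ for some $j\ne j'$. By~\eqref{eqspread} and the Markov property, used for the reversed walk if $j'>j$, it has probability at most $\ell^2R^{-1/8}$.

The second is that every $c_{e_j}$ is linked to $c_{e'}$ for some edge $e'$ of $\pi'$. For fixed $\pi'$, an unconditioned walk from $v$ has this property with probability at most $(\ell R^{-1/8})^\ell\ll x^{-3}$, again by~\eqref{eqspread}. Conditioning on the endpoint multiplies this bound by at most $1/\mathbb P(v'\mid v)$. The expectation of this factor is at most $|\mathcal V_1|\le x^2$, so the second event has probability $O(1/x)$.

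Outside these events there is an edge $e_j$ such that $c_{e_j}$ is linked to none of the other $2\ell-1$ leading coefficients. Since $z_{e_j}$ is regular, $c_{e_j}$ is not degenerate. We apply Proposition~\ref{PrCorr} with $Q_0(h)=P(n_{e_j}(h))$, $D=2d$ and $r=2\ell-1$. It shows that~\eqref{eqwalks} is $O(x^{-\eta})$. This proves case (II) and completes the proof of Proposition~\ref{PrTypes}.\qed

\section{Proof of Theorem~\ref{Th2}}\label{secProof}

We may assume that $\varepsilon\le1/100$. After subdividing the interval, we may also assume that $H\asymp x^{5/9+\varepsilon}$. Let $\mu_0$ be the restriction of $\mu$ to $[1,(2x)^{1/5}]$. Heath-Brown's identity~\cite{HB} and its version for $\mu$ state that, on $[1,2x]$,
\[
\mu=\sum_{j=1}^5(-1)^{j-1}\binom5j\mu_0^{*j}*1^{*(j-1)},\qquad
\Lambda=\sum_{j=1}^5(-1)^{j-1}\binom5j\mu_0^{*j}*1^{*(j-1)}*\log.
\]
Apply a smooth dyadic partition of unity to each factor. We are left with $\lesssim1$ convolutions of at most ten sequences, of sizes $N_1\ge N_2\ge\cdots$ with $\prod N_i\asymp x$. Every factor of size greater than $x^{2/9}$ is smooth. We show that each convolution is covered by Proposition~\ref{PrTypes}.

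Let $j$ be minimal with $N_1\cdots N_j\ge x^{4/9}$. If this product is at most $x^{5/9}$, we have the first alternative in (II). Otherwise
\[
N_1\cdots N_{j-1}<x^{4/9}\qquad\text{and}\qquad Y:=\prod_{i>j}N_i\ll x^{4/9}.
\]
If $j=1$, the convolution is of type (I). If $N_j\le x^{2/9}$, it is of type (II) with $N=N_j$. This always happens for $j\ge3$, since then $N_j^2\le N_1N_2<x^{4/9}$.

In the remaining case $j=2$ and $x^{2/9}<N_2\le N_1<x^{4/9}$, so the first two factors are smooth. The convolution is of type (II) with $N=Y$ if $Y\le x^{2/9}$, and of type (III) otherwise. This proves Theorem~\ref{Th2}, and with it Theorem~\ref{Th1}.\qed

\begin{proof}[Proof of Corollary~\ref{Cor}]
For $0<j<m$ the function $\e(js_b(n)/m)$ is strongly $b$-multiplicative. It is non-periodic, because $(b-1)j/m\notin\Z$. Apply Theorem~\ref{Th2}, with $\varepsilon/2$ in place of $\varepsilon$, to the intervals $(x,x+H']$ with $x^{5/9+\varepsilon/2}\le H'\le H$, and use the trivial bound for smaller $H'$. Proper prime powers contribute $O(x^{1/2}\log^2x)$. Partial summation now gives
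\[
\sum_{x<p\le x+H}\e\bigl(js_b(P(p))/m\bigr)\ll Hx^{-\eta},
\]
and the corollary follows from the orthogonality of additive characters modulo $m$.
\end{proof}

\end{document}
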